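# Counting Near-Optimal Tours and Matchings in the Mean-Field Model

Claude

*Autonomous unpublished manuscript*

## Abstract

How many tours are almost as cheap as the optimal one, and how far from it do they lie? For the travelling salesman problem with independent random edge costs, early work in statistical physics suggested that a tour sampled at low temperature $T$ exceeds the optimum by order $T^2$ per vertex. Aldous and Percus (2003) noted that this would point to a distance of order $T^{2/3}$ from the optimal tour, and left the matter as an open question. We study it by counting good solutions with the cavity method; Dey, Dubey and Molinaro bounded the analogous count for random integer programs.

Our main result is that the number of tours on $N$ vertices within $\varepsilon N$ of the optimum is $\exp((\kappa+o(1))\varepsilon^{2/3}N)$, where $\kappa=(13\zeta(3)/12)^{1/3}$, as $N\to\infty$ and then $\varepsilon\to0$. At temperature $T$, the excess cost per vertex is asymptotic to $\frac{26}{81}\zeta(3)T^3$ and the distance per vertex from the optimum has order $T$. Both suggested exponents are therefore incorrect. The same laws, with explicit constants, hold for minimum matching and for the assignment problem.

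## 1 Introduction

Simulated annealing, local search and enumeration methods for the travelling salesman problem (TSP) spend most of their time among tours that are nearly optimal. It is natural to ask how many such tours there are and where they lie. The standard setting for these questions is the mean-field model, in which edge costs are independent. Mézard and Parisi [9, 10] studied it by placing a Gibbs distribution on the solutions and lowering the temperature. The resulting predictions for the optimal value, sharpened for the TSP by Krauth and Mézard [8], are now theorems [1, 12, 18, 19].

The picture just above the optimum is less clear. Aldous [1] proved that near-optimal assignments share almost all their edges with the optimal one, but gave no rate. Aldous and Percus [2] predicted that changing a fraction $\delta$ of an optimal tour or matching costs order $\delta^3$. They also pointed out an apparent conflict with the low-temperature studies [10, 15]. In their summary, those studies suggest that at temperature $T$ the excess cost scales as $T^2$, while two independent samples differ in a fraction of order $T$ of their edges. They observed that this might force a sample to lie at distance $T^{2/3}$ from the optimum, and posed this as an open question.

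In this paper we determine all three exponents, and we count the near-optimal solutions. We consider problems of the form
$$\mathrm{OPT}=\min\Big\{c(x)=\sum_{e\in x}c_e \;:\; x\in\mathcal F\Big\},$$
where the $c_e$ are independent exponential variables of mean $n$, and $\mathcal F$ is one of the following families:

- the Hamilton cycles of $K_n$;
- the perfect matchings of $K_n$, for $n$ even;
- the perfect matchings of $K_{n,n}$.

Let $N$ be the number of vertices. Let $b$ be the degree of a solution, so $b=2$ for tours and $b=1$ otherwise. Write $x^*$ for the optimal solution and $\Delta(x)=c(x)-\mathrm{OPT}$. The **good solutions** are
$$G(\varepsilon):=\{x\in\mathcal F:\Delta(x)\le\varepsilon N\}.$$
Set
$$\sigma=\tfrac{13}{27}\zeta(3)\ \text{ if } b=2,\qquad \sigma=\tfrac16\zeta(3)\ \text{ if } b=1,\qquad \kappa=(9\sigma/4)^{1/3}.$$
Thus $\kappa\approx1.092$ for tours and $\kappa\approx0.767$ for matchings.

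**Theorem 1.** *For every $\gamma>0$ and every sufficiently small fixed $\varepsilon>0$, with high probability*
$$(1-\gamma)\,\kappa\,\varepsilon^{2/3}N\le\log|G(\varepsilon)|\le(1+\gamma)\,\kappa\,\varepsilon^{2/3}N.$$

Let $Z(T)=\sum_{x\in\mathcal F}e^{-c(x)/T}$. Let $\langle\cdot\rangle$ denote the average under the Gibbs distribution $e^{-c(x)/T}/Z(T)$.

**Theorem 2.** *In each of the three problems the following hold.*

*(a) For every $T>0$, $-\frac TN\log Z(T)$ converges in probability to a constant $f(T)$. With $f(0)=\lim\mathrm{OPT}/N$,*
$$f(T)=f(0)-\tfrac{\sigma}{3}T^3+o(T^3)\qquad(T\to0).$$

*(b) For every $\gamma>0$ and every sufficiently small fixed $T$, with high probability*
$$\big|\langle\Delta(x)\rangle/N-\tfrac{2\sigma}{3}T^3\big|\le\gamma T^3.$$

*(c) There is an absolute constant $c_1>0$ such that, for every sufficiently small fixed $T$ and all large $n$,*
$$c_1TN\le\mathbb E\langle|x\triangle x^*|\rangle\le133\,TN.$$
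*The expected distance between two independent samples also has order $TN$.*

Part (c) answers the question of Aldous and Percus in the negative. Part (b) explains the apparent conflict: the excess cost has order $T^3$, not $T^2$.

Our good solutions are modelled on those of Dey, Dubey and Molinaro [5]. They observe that a good solution can disagree with the relaxed optimum mainly on items of small reduced cost. They then count good solutions by showing that few items lie in a thin slab around the acceptance threshold. Because their items can be flipped independently, the logarithm of the count scales as the square root of the allowed gap (see also [4]). For tours, the same reasoning would give $\sqrt\varepsilon\,N$, which corresponds to an excess cost of order $T^2$.

The degree constraints change this. A vertex with two items in the slab only passes a choice from one edge to the next, and its contribution to the entropy is exactly zero. The leading contribution comes from vertices with *three* items in a slab of width $T$. Their density has order $T^2$, and we compute their contribution exactly.

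Finally, we note the other work on which we build. The cavity equations are those of [8, 9, 10], and the Bethe functional and its product formula are standard [20]. Our uniqueness proof adapts Salez's monotonicity and mass-transport argument for $b$-matchings [13]. The use of a relaxation with penalties, and the zero-temperature conservation law that we perturb, come from Wästlund [19] and Parisi and Wästlund [12]. The comparison of tours with 2-factors goes back to Frieze [7]. The local inequality of Section 5 is related to Vontobel's concavity theorem [17].

The free energy of the bipartite problem was treated at high temperature by Talagrand [16] and is the subject of a recent preprint of Shkrob [14]. We do not claim its existence as new. Near-optimal matchings were studied non-rigorously in [11], and near-minimal spanning trees rigorously in [3]. We know of no earlier proof of the exponent or the constants in Theorem 1, or of the low-temperature laws in Theorem 2.

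Section 2 introduces a relaxation and collects preliminary facts. Section 3 expresses its entropy through reduced costs, and Section 4 evaluates that expression. Section 5 bounds the distance from the optimum. Section 6 returns from the relaxation to tours and matchings, and Section 7 proves Theorems 1 and 2. Section 8 contains some final remarks.

## 2 Preliminaries

### 2.1 A relaxation with slack items

Fix $\theta\ge1$, and let $K_\theta$ be the graph of edges of cost less than $4\theta$. Independently give each vertex $v$ private *slack items*, whose costs $s_{v,1}<s_{v,2}<\cdots$ form a rate-one Poisson process on $(\theta,\infty)$. The *items at $v$* are its slack items and its edges in $K_\theta$.

A *relaxed solution* is a set $x$ of items containing exactly $b$ items at each vertex. Let $\Phi(x)$ be its total cost, let $x^\circ$ be the almost surely unique minimizer, and put $Z_\theta(T)=\sum_xe^{-\Phi(x)/T}$. Distances $|x\triangle x'|$ always count edges only.

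Let $\mathcal T$ be the random tree with root $o$ in which each vertex has slack items as above, and has children whose edge costs form a rate-one Poisson process on $(0,4\theta)$. We use three standard facts.

1. For fixed $r$, the $r$-neighbourhoods of two random vertices of $K_\theta$, with all their costs, converge in total variation to two independent copies of the $r$-neighbourhood of $o$. Hence vertex averages of uniformly integrable local functions converge in $L^1$.
2. With high probability, $K_\theta$ contains only $o(N)$ vertex-disjoint cycles.
3. The tree satisfies the mass-transport identity $\mathbb E\sum_{u\sim o}\varphi(o,u)=\mathbb E\sum_{u\sim o}\varphi(u,o)$ for nonnegative functions $\varphi$ of the tree with two marked vertices.

### 2.2 Choosing $b$ items

Consider items with values $t_1\le t_2\le\cdots$ and summable weights $w_k=e^{-t_k/T}$. Let $e_j$ be the $j$th elementary symmetric function of the weights, with $e_0=1$. Choose a $b$-element set $S$ with probability $P(S)=\prod_{k\in S}w_k/e_b$, and write $p_k=P(k\in S)$. The *threshold* of the items is
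$$X=T\log(e_{b-1}/e_b).$$
At $T=0$ we choose the $b$ smallest values and set $X=t_b$. Let $\ell(u)=1/(1+e^{-u})$.

**Lemma 1.** *For $b\in\{1,2\}$ and $T>0$ the following hold.*

*(i) $p_k=\ell((X'-t_k)/T)$, where $X'$ is the threshold of the items other than $k$.*

*(ii) Distinct items are negatively correlated. Raising the value of an item, or deleting it, increases every other $p_j$, and does so strictly if there are infinitely many items.*

*(iii) For infinitely many items, the derivatives $\partial X/\partial t_k$ are positive and sum to one. The threshold for $b=1$ is at most that for $b=2$.*

*(iv) $X\le t_b+T\log2$, and $|X-t_b|\le T\log\big(2\sum_{k\ge b}e^{-(t_k-t_b)/T}\big)$.*

*(v) If $b$ items other than $k$ have value at most $\tau$, then $p_k\le be^{-(t_k-\tau)/T}$. For $i\le b$, we have $1-p_i\le\sum_{k>b}e^{-(t_k-t_i)/T}$.*

*Proof.* Part (i) follows by expanding $e_b$ in $w_k$. Parts (ii)–(iv) are immediate for $b=1$, so let $b=2$.

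For (ii), let $e_1',e_2'$ refer to the items other than $j,k$. The covariance of $j$ and $k$ has the sign of
$$e_2-(w_j+e_1')(w_k+e_1')=e_2'-(e_1')^2\le0,$$
and $\partial p_j/\partial t_k$ is this covariance times $-1/T$.

For (iii), $\partial X/\partial t_k=p_k-w_k/e_1$. These numbers sum to one, and they are positive because $e_2<e_1(e_1-w_k)$. Also $e_2\le e_1^2$.

For (iv), put $V=\sum_{k\ge2}w_k$. Then $w_2/2\le w_1V/(w_1+V)\le e_2/e_1\le V$.

For (v), exchange the item in question with a missing item, or with a chosen item of index above $b$, respectively. For a fixed partner this exchange is injective. ∎

### 2.3 Known bounds

In all three problems, $\mathrm{OPT}/N$ converges in probability to a finite constant [1, 18, 19]. We only use that $\mathrm{OPT}\le CN$ with high probability.

For $T\le1$ we have
$$\sum_xe^{-\Delta(x)/T}\le\sum_xe^{-\Delta(x)}\le e^{\mathrm{OPT}}\prod_e(1+e^{-c_e}).$$
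The same argument applies to the relaxation. Hence, with high probability,
$$0\le\mathrm{OPT}+T\log Z(T)\le T(\mathrm{OPT}+2N),\qquad 0\le\Phi(x^\circ)+T\log Z_\theta(T)\le T(\Phi(x^\circ)+2N).\tag{1}$$

We also use the following theorem of Frankston, Kahn, Narayanan and Park.

**Theorem 3** ([6], Theorem 1.7 and the remark after it). *Let $W$ be uniform on a finite multiset of subsets of a finite set. Suppose that $|W|\le m$ always, and that $\Pr(W\supseteq A)\le q^{|A|}$ for all $A$. Give the elements independent exponential weights of mean one. Then the minimum weight of a possible value of $W$ has expectation at most $Cmq$, where $C$ is absolute.*

### 2.4 Notation

Logarithms are natural. We write $\operatorname{Ent}$ for Shannon entropy and $h$ for binary entropy, and we use $h(p)\le2\sqrt{p(1-p)}$. The letter $C$ denotes absolute constants. Terms $o(N)$ are meant in probability, with $T$ and $\theta$ fixed. A term $o_\theta(1)$ tends to zero as $\theta\to\infty$ with $T$ fixed. Finally, put
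$$Q(y)=\Pr(\mathrm{Poisson}(y)<b),\qquad R(y)=\int_y^\infty Q(z)\,dz.$$
Thus $Q(y)$ is $e^{-y}$ or $(1+y)e^{-y}$, and $R$ decreases from $b$ to $0$.

## 3 Reduced costs and the number of solutions

In this section we express the entropy of the relaxation as a sum over vertices. For later use, we allow modified edge costs
$$\hat c_e=c_e+a+\lambda(2x_e^\circ-1),\qquad a,\lambda\ge0.$$

Attach a *message* $X_{u\to v}$ to each directed edge. The value of the edge $uv$ at $v$ is $\hat c_{uv}-X_{u\to v}$, and the value of a slack item is its cost. The *cavity equations* require that $X_{v\to u}$ be the threshold of the items at $v$ other than $uv$.

Given a solution of these equations, let $P_v$ be the distribution of Section 2.2 on the items at $v$. The *reduced cost* of $e=uv$ is
$$r_e=\hat c_e-X_{u\to v}-X_{v\to u}.$$
By Lemma 1(i), both $P_u$ and $P_v$ include $e$ with probability $p_e=\ell(-r_e/T)$. So only edges with $|r_e|=O(T)$ are appreciably uncertain.

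We show below that the equations have a unique solution on $\mathcal T$. For $a=\lambda=0$, define
$$s_\theta(T)=\mathbb E\Big[\operatorname{Ent}(P_o)-\frac12\sum_{e\ni o}h(p_e)\Big].\tag{2}$$

**Theorem 4.** *For $T>0$, $-\frac TN\log Z_\theta(T)$ converges in probability to a constant $f_\theta(T)$. For $0<T'<T$,*
$$f_\theta(T')-f_\theta(T)=\int_{T'}^Ts_\theta(\tau)\,d\tau.$$
*Moreover, $\Phi(x^\circ)/N\to f_\theta(0):=\lim_{T\to0}f_\theta(T)$.*

We first show that the messages are determined locally.

**Lemma 2.** *(a) At $T=0$, with costs $c$, the cavity equations on $\mathcal T$ have an almost surely unique solution. Define $x^\circ$ on $\mathcal T$ by taking the $b$ items of smallest value at each vertex. Then $(K_\theta,x^\circ)$ converges locally to $(\mathcal T,x^\circ)$.*

*(b) For $T>0$ and costs $\hat c$, the equations have a unique solution on $K_\theta$ and on $\mathcal T$, and the former converges locally to the latter. The true edge marginals $\bar p_e$ of the relaxed Gibbs distribution satisfy $\mathbb E\sum_e|\bar p_e-p_e|=o(N)$.*

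*Proof.* Let $\bar X_v$ be the threshold of the slack items of $v$ alone. Every message leaving $v$ is at most $\bar X_v$.

For a directed edge of $\mathcal T$, run the equations through $r$ levels of the branch behind it. Start with arbitrary messages in $[-\infty,\bar X_v]$ at the vertices $v$ of level $r$. Each step reverses order, so the result lies in an interval whose ends come from the extreme starting values. These intervals are nested and shrink to a finite interval $[A,B]$. Applying the equations to the messages $B$ gives $A$, and conversely.

Let $m^A$ and $m^B$ be the expected numbers of edges chosen at $o$ when the incoming messages are $A$ and $B$, respectively. For $T>0$,
$$m^B=\sum_{u\sim o}\ell\Big(\frac{B_{u\to o}+A_{o\to u}-\hat c_{ou}}T\Big),$$
and $m^A$ is the same sum with $A$ and $B$ exchanged. At $T=0$ the same formulas hold with $\ell$ replaced by a step function; ties have probability zero.

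Mass transport gives $\mathbb Em^A=\mathbb Em^B$. Lowering the value of an edge can only make slack items less likely, so $m^A\le m^B$. Hence $m^A=m^B$ almost surely. For $T>0$, the strictness in Lemma 1(ii) gives $A=B$.

For $T=0$, suppose that $\Pr(A<B)>0$. We claim that $\Pr(A<B,\ A<3\theta)>0$. Otherwise, with positive probability a vertex has exactly $b$ children, all with $3\theta\le A<B$. Those edges have smaller values than all slack items. The outgoing messages then satisfy $A<B<\theta$, a contradiction.

Consequently, with positive probability $o$ has exactly one child, with edge cost $c$, and
$$\max(\theta,c-B)<s_{o,b}<c-A.$$
On this event $m^A<m^B$, again a contradiction. So $A=B$ also at $T=0$.

On the finite graph, for $T>0$, the equations map a compact box into itself. By Lemma 1(iii) and the presence of slack items, their Jacobian has $\ell_\infty$ operator norm less than one. They therefore have a unique solution, which is smooth in $T$ and in the costs.

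Finally, suppose that the $r$-neighbourhood of an edge is a tree, and condition on the status of all edges outside it. Each boundary vertex then needs $b'\le b$ further items. It sends the threshold of its slack items for $b'$, or $-\infty$ if $b'=0$. This value lies in $[-\infty,\bar X_v]$. On a tree, the equations compute the conditional marginal exactly, and at $T=0$ they compute the conditional optimum. Thus the true marginal and $p_e$ obey the same bounds from the depth-$r$ intervals. Let $n\to\infty$ and then $r\to\infty$. This first proves (a), which makes $\hat c$ locally determined, and then proves (b). ∎

On $K_\theta$, define the Bethe functional
$$\mathcal B=T\sum_v\log e_b(\text{weights at }v)-T\sum_e\log(1+e^{-r_e/T}).$$
Write $\hat\Phi$ and $\hat Z_\theta$ for the cost and the partition function with edge costs $\hat c$. For a relaxed solution $x$, let $S_v$ be its set of items at $v$. Put $p_e(1)=p_e$ and $p_e(0)=1-p_e$.

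**Lemma 3.** *We have $T\log\hat Z_\theta=\mathcal B+o(N)$. For every relaxed solution $x$,*
$$\hat\Phi(x)+\mathcal B=T\sum_vD_v(x),\qquad D_v(x):=-\log P_v(S_v)+\frac12\sum_{e\ni v}\log p_e(x_e).\tag{3}$$

*Proof.* The two weights of an edge $e$ multiply to $e^{-\hat c_e/T}e^{-r_e/T}$. Hence
$$\frac{\prod_vP_v(S_v)}{\prod_ep_e(x_e)}=e^{-(\hat\Phi(x)+\mathcal B)/T},$$
which is (3).

At a solution of the cavity equations, the derivative of $\mathcal B$ in $X_{u\to v}$ is $P_v(uv\in S)-p_{uv}=0$. We may therefore differentiate $\mathcal B$ with the messages held fixed. This gives
$$\frac{d\mathcal B}{da}=-\sum_ep_e,\qquad\frac{d\mathcal B}{dT}=\sum_v\operatorname{Ent}(P_v)-\sum_eh(p_e).\tag{4}$$

The derivative of $T\log\hat Z_\theta$ in $a$ is $-\sum_e\bar p_e$. As $a\to\infty$, both $\mathcal B$ and $T\log\hat Z_\theta$ tend to the value obtained from slack items alone. Both $p_{uv}$ and $\bar p_{uv}$ are at most
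$$\min\{1,e^{(\bar X_u+\bar X_v-\hat c_{uv})/T}\},$$
whose integral over $a$ has finite moments. Integrating in $a$, Lemma 2(b) and dominated convergence finish the proof. ∎

*Proof of Theorem 4.* The same integration in $a$ shows that $\frac TN\log Z_\theta(T)$ converges to a constant. Now integrate the second identity of (4) in $T$. The term at a vertex is bounded in absolute value by $\sum_kh(p_k)$, summed over its items. By Lemma 1(v), this is bounded in $L^2$, uniformly on compact intervals of temperatures. So its vertex average converges to (2).

The last assertion follows from (1), since $\Phi(x^\circ)\le b\sum_vs_{v,b}$. ∎

## 4 Number of items near the threshold

We now evaluate (2) at low temperature.

**Theorem 5.** $\displaystyle\lim_{T\to0}\ \limsup_{\theta\to\infty}\ \big|s_\theta(T)/T^2-\sigma\big|=0.$

Let $X$ have the law of a message on $\mathcal T$, and let $F(t)=\Pr(X>t)$. The values $t_1<t_2<\cdots$ of the items at $o$ form a Poisson process of intensity
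$$g(t)=F(-t)-F(4\theta-t)+\mathbf 1(t>\theta)\le2.\tag{5}$$
Their threshold again has the law of $X$. Put $M(t)=\int_{-\infty}^tg$.

The bound $g\le2$ is our slab estimate. Given $t_i$, the gap $t_{i+j}-t_i$ stochastically dominates half a sum of $j$ standard exponential variables. Hence
$$\mathbb E\,e^{-(t_{i+j}-t_i)/u}\le\Big(\frac{2u}{1+2u}\Big)^j\qquad(u>0).\tag{6}$$
Together with Lemma 1(v), this gives $|s_\theta(T)|\le C(1+T)$ for all $\theta$.

### 4.1 Only triples contribute

For any family of items, define
$$\psi=\operatorname{Ent}(P)-\frac12\sum_kh(p_k).$$
If one of two items is chosen, then $\psi=0$. Let $\psi_3(u,v)$ be the value of $\psi$ when one of three items with values $0,Tu,Tv$ is chosen, where $0<u<v$.

Entropy on a set of bounded size is $\frac12$-Hölder in total variation. The third item has probability at most $e^{-v}$, so
$$|\psi_3(u,v)|\le Ce^{-v/2}.\tag{7}$$

Put $a_k=t_k/T$ and
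$$\psi^+=\psi_3(a_{b+1}-a_b,\,a_{b+2}-a_b),\qquad\psi^-=\mathbf 1(b=2)\,\psi_3(a_3-a_2,\,a_3-a_1).$$
The second term describes three items of which one is left out.

**Lemma 4.** *For the items at $o$, we have $\mathbb E|\psi-\psi^+-\psi^-|\le CT^3$.*

*Proof.* Let
$$\omega=\sum_{i\le b}\ \sum_{k\ge i+3}e^{-(a_k-a_i)/4}.$$
By (6), $\mathbb E\omega\le CT^3$. We show that the error is at most $C\omega$.

Take $I=\{b,b+1,b+2\}$ if $b=1$ or $a_4-a_2\le a_3-a_1$. Otherwise take $I=\{1,2,3\}$. Let $\epsilon_k=1-p_k$ for $k\le b$, and $\epsilon_k=p_k$ for $k>b$.

When $b=2$, the larger of $a_4-a_2$ and $a_3-a_1$ is at least $(a_4-a_1)/2$. Lemma 1(v) therefore gives, in every case,
$$\sum_{k\notin I}\sqrt{\epsilon_k}\le C\omega.$$
In particular $\sum_{k\notin I}h(p_k)\le C\omega$, and so $0\le\operatorname{Ent}(S)-\operatorname{Ent}(S\cap I)\le C\omega$.

Condition on all items outside $I$ having their zero-temperature status. This changes the law of $S\cap I$ by at most $\sum_{k\notin I}\epsilon_k\le C\omega^2$ in total variation. The conditional law is the three-item law corresponding to $I$. By Hölder continuity, $\psi$ is within $C\omega$ of the corresponding term $\psi^\pm$. The other term is at most $C\omega$ in absolute value, by (7). ∎

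**Lemma 5.** $\displaystyle\iint_{0<u<v}\psi_3(u,v)\,du\,dv=\zeta(3)/2$.

*Proof.* We have $\psi_3=\frac12\sum_{k=1}^3\varphi(p_k)$, where
$$\varphi(p)=(1-p)\log(1-p)-p\log p.$$
The change of variables to the simplex gives $du\,dv=dp_1\,dp_2/(p_1p_2p_3)$. The region $0<u<v$ is one of six symmetric parts of the simplex.

By (7), we may restrict to $p_1,p_2,p_3\ge\eta$ and let $\eta\to0$. Using symmetry and integrating out $p_2$, the restricted integral equals
$$\frac12\int_\eta^{1-2\eta}\frac{\varphi(p)}{p(1-p)}\log\frac{1-p-\eta}{\eta}\,dp.$$
Since $\varphi(1-p)=-\varphi(p)$, the part containing $\log(1/\eta)$ is $O(\eta\log^2\eta)$. The limit is therefore
$$\frac12\int_0^1\Big(\frac{\log^2(1-p)}p-\frac{\log p\,\log(1-p)}{1-p}\Big)dp=\frac{2\zeta(3)-\zeta(3)}2.\qquad∎$$

### 4.2 The density of items

It remains to find the density of triples. We use an approximate form of the conservation law of [12].

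**Lemma 6.** *There is an absolute constant $c_0\in(0,1)$ such that, for all small $T$ and all $\theta\ge\theta(T)$:*

*(i) $M(t)\ge c_0t$ for $t\ge0$, and $M(-\theta)\le2T$;*

*(ii) for $|t|<\theta$,*
$$|g(t)-Q(M(-t))|\le C\sqrt T,\qquad|R(M(t))+R(M(-t))-b|\le CT.$$

*Proof.* Let $F_0(t)=\Pr(t_b>t)=Q(M(t))$. By Lemma 1(iv) and (6),
$$\int|F-F_0|\le\mathbb E|X-t_b|\le2T.$$
Since $F$ is monotone and $F_0$ is 2-Lipschitz, it follows that $\sup|F-F_0|\le C\sqrt T$.

We have $X\le s_{o,b}+1$, so $2\theta F(3\theta)\le T$ for large $\theta$. By (5), on $(-\theta,\theta)$ the difference $g(t)-F_0(-t)$ is at most $C\sqrt T$ in absolute value, and has $L^1$ norm at most $3T$. This proves the first bound in (ii).

Let $J(t)=R(M(t))+R(M(-t))$. Almost everywhere,
$$J'(t)=-F_0(t)g(t)+F_0(-t)g(-t).$$
This expression vanishes if $g(t)$ is replaced throughout by $F_0(-t)$. Hence $J$ varies by at most $6T$ on $[-\theta,\theta]$.

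By (5), Lemma 1(iv) and the independence of the slack items,
$$M(-\theta)\le\mathbb E(X-\theta)^+\le bF_0(\theta)+T.\tag{8}$$
In particular $M(-\theta)\le3$. Thus $2R(M(0))=J(0)\ge R(3)-6T$, so $M(0)\le C$ for small $T$. It follows that $F_0(0)$, and hence $F(0)$, is bounded below by a positive absolute constant.

Now (5) gives $g\ge c_0$ on $(0,\infty)$. So $M(\theta)\to\infty$ as $\theta\to\infty$, and (8) gives $M(-\theta)\le2T$. Therefore $J(\theta)=b+O(T)$, which proves the second bound in (ii). ∎

### 4.3 Proof of Theorem 5

The expression (2) differs from $\mathbb E\psi$ by half the expected sum of $h(p_k)$ over slack items. By Lemma 1(i) and the Mecke formula for Poisson processes, that sum has expectation
$$\int_\theta^\infty\mathbb E\,h\Big(\ell\Big(\frac{X-s}T\Big)\Big)ds\le2\,\mathbb Ee^{c_0X/2}\int_\theta^\infty e^{-c_0s/2}\,ds.$$
Lemmas 1(iv) and 6(i) bound $\mathbb Ee^{c_0X/2}$ uniformly, so this is $o_\theta(1)$. By Lemma 4, it remains to evaluate $\mathbb E(\psi^++\psi^-)$ as $T\to0$ with $\theta\ge\theta(T)$.

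Let $t(m)=\inf\{t:M(t)\ge m\}$ and $\pi_j(m)=e^{-m}m^j/j!$. The joint density of consecutive Poisson points gives, with $t=t(m)$,
$$\frac{\mathbb E\psi^+}{T^2}=\iint_{0<u<v}\psi_3(u,v)\int_0^\infty\pi_{b-1}(m)\,g(t+Tu)\,g(t+Tv)\,e^{-M(t+Tv)+m}\,dm\,du\,dv.$$
For $b=2$, it also gives
$$\frac{\mathbb E\psi^-}{T^2}=\iint_{0<u<v}\psi_3(u,v)\int_0^\infty\pi_0(m)\,g(t-Tu)\,g(t-Tv)\,dm\,du\,dv.$$

Fix $m,u,v>0$, and define $y(m)$ by $R(m)+R(y(m))=b$. Recall that $M$ is 2-Lipschitz. By Lemma 6(i), all arguments of $g$ eventually lie in $(-\theta,\theta)$. By Lemma 6(ii), each factor $g$ tends to $Q(y(m))$. The exponential factor tends to one.

The weights $\pi_j$ that occur sum to $Q$. By (7), dominated convergence and Lemma 5,
$$\frac{\mathbb E(\psi^++\psi^-)}{T^2}\longrightarrow\frac{\zeta(3)}2\int_0^\infty Q(m)\,Q(y(m))^2\,dm=\frac{\zeta(3)}2\int_0^\infty Q(y)^3\,dy.$$
The last step uses $Q(m)\,dm=-Q(y)\,dy$. The final integral is $1/3$ for $b=1$. For $b=2$ it is
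$$\int_0^\infty(1+y)^3e^{-3y}\,dy=\frac{26}{27}.$$
In both cases the limit is $\sigma$. ∎

## 5 Distance from the optimum

To control the distance, we reward each edge on which a solution differs from $x^\circ$. Put
$$\Gamma(\lambda)=\frac TN\log\sum_x\exp\Big(-\frac{\Phi(x)-\Phi(x^\circ)-\lambda|x\triangle x^\circ|}T\Big),$$
where the sum is over relaxed solutions.

**Theorem 6.** *For fixed $\theta$, $T>0$ and $\lambda\ge0$, with high probability*
$$\Gamma(\lambda)\le2\big(f_\theta(0)-f_\theta(T)\big)+64\lambda^2/T+o(1).$$

The reason is that the term $D_v$ in (3) detects two competing alternatives at one vertex. By independence, the frequency of two alternatives is at least a constant times the square of the frequency of one.

Fix a set $S^\circ$ of $b$ items at a vertex, and scale the weights so that their product over $S^\circ$ is one. Split the other items into two classes. Let $1+Y_i$ be the value of $e_b$ on $S^\circ$ together with class $i$, and put $q_i=Y_i/(1+Y_i)$.

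**Lemma 7.** *If $x$ uses $S^\circ$ at $v$, then $D_v(x)\ge q_1q_2/4$. Moreover, $P_v(S\ne S^\circ)\le q_1+q_2$.*

*Proof.* Let $z=1/P_v(S^\circ)$ be the value of $e_b$ on all items. For $b=1$ we have $z=1+Y_1+Y_2$.

For $b=2$ there is an additional term $W_1W_2$, where $W_i$ is the total weight of class $i$. The two weights in $S^\circ$ sum to at least 2, so $Y_i\ge2W_i$. In both cases,
$$z\le(1+Y_1)(1+Y_2)\big(1-\tfrac34q_1q_2\big).\tag{9}$$
In particular $1-1/z\le q_1+q_2$.

Adding the analogous terms for slack items to the sum in (3) can only decrease it. Thus
$$2D_v(x)\ge\log\Big(z\prod_{k\in S^\circ}p_k\Big)+\log\Big(z\prod_{k\notin S^\circ}(1-p_k)\Big).$$
The first logarithm is nonnegative by negative correlation.

For the second, delete the items of one class one at a time. By Lemma 1(ii), the product of $1-p_k$ over that class is at least the probability of choosing none of its items. These probabilities are $(1+Y_2)/z$ and $(1+Y_1)/z$. By (9), the second logarithm is therefore at least $\frac34q_1q_2$. ∎

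*Proof of Theorem 6.* Use the costs $\hat c$ with $a=0$. Then
$$\hat\Phi(x)-\hat\Phi(x^\circ)=\Phi(x)-\Phi(x^\circ)-\lambda|x\triangle x^\circ|.$$
By Lemma 2, the mean of $|x\triangle x^\circ|/N$ under the modified Gibbs distribution converges to a constant $\delta$. With $S^\circ$ the set that $x^\circ$ uses at $o$, we have $\delta\le2\,\mathbb E P_o(S\ne S^\circ)$.

Lemma 3, the nonnegativity of $D_v$, and Fatou's lemma give
$$\Gamma(\lambda)\ge T\,\mathbb ED_o(x^\circ)-o(1).$$

Consider a branch attached to $o$. Inside it, $x^\circ$ is determined by the branch and by the status of the connecting edge. Indeed, moving away from $o$, each vertex takes its best remaining items according to the zero-temperature messages directed towards $o$.

Each item at $o$ therefore carries three numbers that depend only on its own cost and branch:

- its zero-temperature value;
- its modified value if it belongs to $S^\circ$;
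- its modified value if it does not.

These triples form a Poisson process, and $S^\circ$ consists of the $b$ items with smallest first coordinate. Conditional on those $b$ triples, the remaining triples form a Poisson process.

Split the remaining items by fair coins. Then $q_1$ and $q_2$ are conditionally independent and identically distributed. Lemma 7 and Jensen's inequality give
$$\mathbb ED_o(x^\circ)\ge\tfrac14(\mathbb Eq_1)^2\ge\delta^2/64.$$

Write $\Lambda=f_\theta(0)-f_\theta(T)$. Since $\Gamma$ is convex and $\Gamma(0)\to\Lambda$,
$$T\delta^2/64-o(1)\le\Gamma(\lambda)\le\Lambda+\lambda\delta+o(1).$$
Also $\lambda\delta\le T\delta^2/128+32\lambda^2/T$. Together these imply $\lambda\delta\le\Lambda+64\lambda^2/T$, which proves the theorem. ∎

## 6 From the relaxation to tours and matchings

We now show that the relaxation loses nothing as $\theta\to\infty$.

**Theorem 7.** *For every $T\ge0$, the limit $f(T)=\lim_{\theta\to\infty}f_\theta(T)$ exists. In probability, $-\frac TN\log Z(T)\to f(T)$ for $T>0$, and $\mathrm{OPT}/N\to f(0)$.*

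One direction follows by replacing expensive edges with slack items.

**Lemma 8.** *For $T>0$ and $0\le\lambda\le\frac12$, with high probability*
$$T\log\sum_{x\in\mathcal F}e^{-(c(x)-\lambda|x\triangle x^\circ|)/T}\le N\Gamma(\lambda)-\Phi(x^\circ)+o_\theta(1)N.$$
*Moreover, $\Phi(x^\circ)\le CN$ with high probability, where $C$ does not depend on $\theta$.*

*Proof.* Given $x\in\mathcal F$, remove the set $E$ of its edges of cost at least $4\theta$. Fill the vacancies with the cheapest slack items, and call the result $\tilde x$.

Put $U=b\sum_v(s_{v,b}-3\theta/2)^+$. The slack items used cost at most $3\theta|E|+U$. Hence
$$c(x)-\lambda|x\triangle x^\circ|\ge\Phi(\tilde x)-\lambda|\tilde x\triangle x^\circ|+c(E)/8-U.$$
The pair $(\tilde x,E)$ determines $x$. Summing over $E$ contributes a factor of at most $\prod_{c_e\ge4\theta}(1+e^{-c_e/(8T)})$. By the law of large numbers, its logarithm and $U$ are both $o_\theta(1)N$.

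Taking $x=x^*$ and $\lambda=0$ gives $\Phi(x^\circ)\le\mathrm{OPT}+U$, and the last assertion follows. ∎

For the other direction, we repair a relaxed solution using fresh costs.

**Lemma 9.** *Fix $0<\gamma\le1/100$, let $n$ be large, and put $k=\lceil\gamma N\rceil$. Let $x$ be an edge set of maximum degree at most $b$, with total degree deficiency at most $\gamma N$ and at most $\gamma N/2$ cycles. Let $c''$ be an independent copy of the costs. One can turn $x$ into a member of $\mathcal F$ by deleting at most $2k$ edges and adding $2k$ edges, whose expected total $c''$-cost is at most $C\sqrt\gamma\,N$.*

*Proof.* If $b=2$, delete at most $k$ edges to obtain exactly $k$ paths covering the vertices, allowing single vertices as paths. Orient the paths and put them in a uniformly random cyclic order. Join each end to the next start by a *virtual edge*.

If $b=1$, delete at most $k$ edges to leave exactly $2k$ unmatched vertices. Divide them into two halves, using the two sides in the bipartite case. Join the halves by a uniformly random matching of virtual edges.

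Call the endpoints of virtual edges *terminals*. At least $N/4$ real edges avoid all terminals. Assign distinct such edges to the $k$ virtual edges, uniformly at random.

Successively replace each virtual edge $uu'$ and its assigned edge $vv'$ by either $uv,u'v'$ or $uv',u'v$. Choose an option that preserves a Hamilton cycle, or a perfect matching of the host graph, as appropriate. Let $W$ be the set of the $2k$ added edges.

Fix a set $A$ of $j$ edges. If $A\subseteq W$, each edge of $A$ joins a terminal to an endpoint of an assigned edge. There are at most $4^j$ ways to specify, for all edges of $A$, the role of the terminal and the assigned real edge.

Suppose that such a specification uses $i\le j/2$ real edges twice. It then prescribes $i$ virtual edges, an event of probability at most $(C/k)^i$. It also prescribes the assignments of $j-i$ virtual edges, an event of conditional probability at most $(8/N)^{j-i}$. Since $k\le N$,
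$$\Pr(A\subseteq W)\le\big(C/\sqrt{kN}\big)^j.$$
Apply Theorem 3 with $m=2k$, and multiply by the mean cost $n$. ∎

*Proof of Theorem 7.* Fix $T>0$. Lemma 8 with $\lambda=0$ gives, with high probability,
$$\tfrac TN\log Z(T)\le-f_\theta(T)+o_\theta(1).\tag{10}$$

For the reverse bound, write $c=\min\{c'/(1-\eta),\,c''/\eta\}$, where $c'$ and $c''$ are independent copies of the costs and $\eta$ is chosen below. Form the relaxation using $c'$.

For a constant $C_1$ depending only on $T$, the relaxed solutions with $\Phi\le C_1N$ carry at least half of $Z_\theta(T)$, with high probability. Indeed, the others carry at most $e^{-C_1N/(2T)}Z_\theta(2T)$. Here $\log Z_\theta(2T)\le C(1+T)N$, whereas $Z_\theta(T)\ge e^{-CN/T}$ by Lemma 8.

Each such solution uses at most $\gamma N$ slack items, where $\gamma=C_1/\theta$. It also has only $o(N)$ cycles. Apply Lemma 9 to its edge set. By Markov's inequality, with probability $1-o_\theta(1)$, solutions carrying at least a quarter of $Z_\theta(T)$ can be repaired at $c''$-cost at most $\gamma^{1/4}N$.

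Take $\eta=\gamma^{1/8}$. Each repaired solution then has $c$-cost at most the $c'$-cost of the original edge set plus $o_\theta(1)N$.

The graph $K_\theta$ has $O(\theta N)$ edges. So a given member of $\mathcal F$ arises from at most
$$\exp\big(O(\gamma\log(\theta/\gamma))N\big)=e^{o_\theta(1)N}$$
edge sets. For each edge set, the total weight of its possible slack items is at most
$$\prod_{v,j}(1+e^{-s_{v,j}/T})=e^{o_\theta(1)N}.$$
It follows that, with probability $1-o_\theta(1)$ for large $n$,
$$\tfrac TN\log Z(T)\ge-f_\theta(T)-o_\theta(1).$$

Combining this with (10), for two values of $\theta$, shows that $f_\theta(T)$ is Cauchy. It also proves the stated convergence for $T>0$. The case $T=0$ follows from (1), because Lemma 8 makes that estimate uniform in $\theta$. ∎

## 7 Proof of Theorems 1 and 2

**The free energy.** By Theorems 4 and 7,
$$f(T')-f(T)=\lim_{\theta\to\infty}\int_{T'}^Ts_\theta(\tau)\,d\tau.$$
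The integrands are uniformly bounded. Apply Theorem 5 and Fatou's lemma to $|s_\theta(\tau)-\sigma\tau^2|$, and then let $T'\to0$ using (1). This gives
$$f(0)-f(T)=\tfrac\sigma3T^3+o(T^3),$$
which proves Theorem 2(a).

**The excess cost.** Put $\beta=1/T$ and
$$L_n(\beta)=\frac1N\log\sum_{x\in\mathcal F}e^{-\beta\Delta(x)}.$$
We have shown that $L_n(\beta)$ converges in probability to a function $L(\beta)=(\sigma/3+o(1))\beta^{-2}$, where $o(1)$ refers to $\beta\to\infty$.

Let $u_T=\frac{2\sigma}3T^3$. For fixed small $\eta>0$,
$$L((1\mp\eta)\beta)-L(\beta)=\pm\eta\beta u_T\,(1+O(\eta))+o(T^2).\tag{11}$$
The function $L_n$ is convex, and $-L_n'(\beta)=\langle\Delta\rangle/N$. Taking first $\eta$ and then $T$ small in (11) proves Theorem 2(b).

By the exponential Markov inequality, (11) also gives a concentration statement. For fixed $\gamma>0$ and small $T$, with high probability all but an exponentially small part of the Gibbs mass lies on solutions with
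$$(1-\gamma)u_TN\le\Delta(x)\le(1+\gamma)u_TN.\tag{12}$$

**The number of good solutions.** Choose $T$ so that $u_T=\varepsilon$. Then
$$\tfrac1N\log|G(\varepsilon)|\le\beta\varepsilon+L_n(\beta),$$
and the right side converges to $(1+o(1))\sigma T^2$. Moreover,
$$\sigma T^2=\sigma\Big(\frac{3\varepsilon}{2\sigma}\Big)^{2/3}=\kappa\varepsilon^{2/3}.$$

For the lower bound, choose $T$ so that $(1+\gamma)u_T=\varepsilon$. The solutions in (12) belong to $G(\varepsilon)$. Their weights $e^{-\beta\Delta}$ sum to at least $\frac12e^{NL_n(\beta)}$, and each weight is at most $e^{-(1-\gamma)\beta u_TN}$. Thus
$$\tfrac1N\log|G(\varepsilon)|\ge L_n(\beta)+(1-\gamma)\beta u_T-\tfrac{\log2}N.$$
The right side converges to $(1-O(\gamma)-o(1))\kappa\varepsilon^{2/3}$. Since $\gamma$ is arbitrary, Theorem 1 follows.

**The distance, from above.** Take $T$ small enough that $f(0)-f(T)\le T^3/2$, and put $\lambda=T^2$. For $\theta$ sufficiently large, Theorems 6 and 7 and Lemma 8 give, with high probability,
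$$\sum_{x\in\mathcal F}e^{-\Delta(x)/T}\,e^{T|x\triangle x^\circ|}\le e^{66T^2N}.$$
The term $x=x^*$ shows that $|x^*\triangle x^\circ|\le66TN$. Since $\sum_xe^{-\Delta(x)/T}\ge1$, Jensen's inequality also gives $\langle|x\triangle x^\circ|\rangle\le66TN$.

Hence $\langle|x\triangle x^*|\rangle\le132TN$ with high probability. The distance is always at most $2N$, so the upper bound in Theorem 2(c) follows.

**The distance, from below.** Let $\mu_e=\langle x_e\rangle$, and let $\mu_e^0\ge\mu_e$ be its value when $c_e$ is replaced by zero. We have $\partial\mu_e/\partial c_e=-\mu_e(1-\mu_e)/T$. Integration by parts against the exponential density gives
$$\mathbb E\sum_e\mu_e(1-\mu_e)=\frac Tn\,\mathbb E\sum_e\mu_e^0-\frac{TbN}{2n}.\tag{13}$$

By part (b), $\langle c(x)\rangle\le CN$ with high probability. So, for an absolute constant $C_2$ and large $n$,
$$\frac N5\le\mathbb E\sum_e\mu_e\mathbf 1(c_e\le C_2)\le\frac{C_2}n\,\mathbb E\sum_e\mu_e^0.$$
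The last step uses that $\mu_e^0$ is independent of $c_e$. Thus (13) is at least $c_1TN$.

Finally, $\langle|x\triangle x^*|\rangle\ge\sum_e\mu_e(1-\mu_e)$, and the mean distance between two independent samples is exactly $2\sum_e\mu_e(1-\mu_e)$. This completes the proof of Theorem 2. ∎

## 8 Final remarks

The constant $\sigma$ is a product of two factors. The factor $\zeta(3)/2$ is the integrated entropy of a three-way near-tie and does not depend on the problem. The factor $\int_0^\infty Q^3$ is the density of such near-ties. The conservation law makes this density elementary, so $\sigma$ has a closed form even for the TSP, whose optimal value is known only through an implicit integral [12, 18].

Theorem 1 also limits a natural enumeration strategy. Given a lower bound on the optimum, one may try to list all solutions whose cost lies within the remaining gap, as in the analysis of [5]. If the cutoff exceeds the optimal tour by $\varepsilon N$, with $\varepsilon$ small and fixed, this list has size $\exp((\kappa+o(1))\varepsilon^{2/3}N)$. This holds regardless of how the list is generated.

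Our theorems concern exponential edge costs, and they let $n\to\infty$ before $\varepsilon$ or $T$ tends to zero. We do not determine the constant in Theorem 2(c). We also do not treat gaps that shrink with $n$, other pseudo-dimensions, or the Euclidean models discussed in [2].

## References

[1] D. Aldous. The ζ(2) limit in the random assignment problem. *Random Structures & Algorithms* 18 (2001), 381–418.

[2] D. Aldous and A. G. Percus. Scaling and universality in continuous length combinatorial optimization. *Proc. Natl. Acad. Sci. USA* 100 (2003), 11211–11215.

[3] D. Aldous, C. Bordenave and M. Lelarge. Near-minimal spanning trees: a scaling exponent in probability models. arXiv:math/0609547.

[4] S. Borst, D. Dadush, S. Huiberts and S. Tiwari. On the integrality gap of binary integer programs with Gaussian data. *Mathematical Programming* 197 (2023).

[5] S. S. Dey, Y. Dubey and M. Molinaro. Branch-and-bound solves random binary IPs in polytime. arXiv:2007.15192.

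[6] K. Frankston, J. Kahn, B. Narayanan and J. Park. Thresholds versus fractional expectation-thresholds. *Annals of Mathematics* 194 (2021).

[7] A. Frieze. On random symmetric travelling salesman problems. *Mathematics of Operations Research* 29 (2004).

[8] W. Krauth and M. Mézard. The cavity method and the travelling-salesman problem. *Europhysics Letters* 8 (1989).

[9] M. Mézard and G. Parisi. Replicas and optimization. *Journal de Physique Lettres* 46 (1985).

[10] M. Mézard and G. Parisi. A replica analysis of the travelling salesman problem. *Journal de Physique* 47 (1986).

[11] A. Pagnani, G. Parisi and M. Ratiéville. Near optimal configurations in mean field disordered systems. arXiv:cond-mat/0307250.

[12] G. Parisi and J. Wästlund. Mean field matching and TSP in pseudo-dimension 1. arXiv:1801.00034.

[13] J. Salez. Weighted enumeration of spanning subgraphs in locally tree-like graphs. *Random Structures & Algorithms* 43 (2013).

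[14] J. Shkrob. Free energy of the bipartite random assignment problem. arXiv:2611.30801.

[15] N. Sourlas. Statistical mechanics and the travelling salesman problem. *Europhysics Letters* 2 (1986).

[16] M. Talagrand. An assignment problem at high temperature. *Annals of Probability* 31 (2003).

[17] P. O. Vontobel. The Bethe permanent of a nonnegative matrix. *IEEE Transactions on Information Theory* 59 (2013).

[18] J. Wästlund. The mean field traveling salesman and related problems. *Acta Mathematica* 204 (2010).

[19] J. Wästlund. Replica symmetry of the minimum matching. *Annals of Mathematics* 175 (2012).

[20] J. S. Yedidia, W. T. Freeman and Y. Weiss. Constructing free-energy approximations and generalized belief propagation algorithms. *IEEE Transactions on Information Theory* 51 (2005).
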